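\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathrm B}
\newcommand{\W}{\mathrm W}
\newcommand{\Le}{\mathrm L}
\newcommand{\Co}{\mathrm C}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\DD}{\mathscr D}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Interior gradient estimates at linear growth]{The sharp ellipticity threshold\\ for interior gradient estimates}
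\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the ellipticity of the area integrand does not imply interior regularity of scalar $\BV$-minimizers: for $n\geq 8$, there are smooth, autonomous, $3$-elliptic integrands of linear growth whose minimizers are discontinuous. Conversely, improving the lower ellipticity bound by any factor that tends to infinity yields interior gradient estimates in all dimensions. At the threshold itself, minimizers are regular if they are continuous or if $n=2$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
By the interior gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM}, minimizers of the non-parametric area integral
\[
\int_\Omega E(\nabla u)\dd x,\qquad E(z):=\sqrt{1+|z|^2},
\]
are smooth in every dimension. This paper concerns the question of how much ellipticity a general integrand needs for the same conclusion. Let $n\geq2$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $F\colon\R^n\to\R$ be convex and \emph{of linear growth}, that is,
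\begin{equation}\label{eq:growth}
c_1|z|-c_2\leq F(z)\leq c_3(1+|z|)\qquad\text{for all }z\in\R^n
\end{equation}
with $c_1,c_2,c_3>0$. For $u_0\in\W^{1,1}(\Omega)$, the problem of minimizing $\int_\Omega F(\nabla u)\dd x$ in $u_0+\W^{1,1}_0(\Omega)$ need not have a solution. One therefore minimizes the relaxed functional
\begin{equation}\label{eq:relaxed}
\int_\Omega F(\nabla u)\dd x+\int_\Omega F^\infty\Big(\frac{\mathrm{dD}^su}{\mathrm d|\mathrm D^su|}\Big)\dd|\mathrm D^su|+\int_{\partial\Omega}F^\infty\big((u_0-u)\nu_{\partial\Omega}\big)\dd\mathscr H^{n-1}
\end{equation}
over $\BV(\Omega)$, where $F^\infty$ is the recession function. Its minimizers are called \emph{$\BV$-minimizers}. All functions $u$ in this paper are scalar.

\subsection{The borderline ellipticity $\mu=3$}
An integrand $F\in\Co^2(\R^n)$ with \eqref{eq:growth} is \emph{$\mu$-elliptic} if, for some $0<\lambda\leq\Lambda$,
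\begin{equation}\label{eq:mu}
\lambda(1+|z|)^{-\mu}|\xi|^2\leq\langle\nabla^2F(z)\xi,\xi\rangle\leq\Lambda(1+|z|)^{-1}|\xi|^2\qquad\text{for all }z,\xi\in\R^n.
\end{equation}
The area integrand corresponds to $\mu=3$. Both sides of this value are understood. For $\mu<3$, Bildhauer \cite{Bil02,Bil03} proved interior $\Co^{1,\alpha}$-regularity for bounded data. For $\mu>3$, Gmeineder \cite{Gme} recently constructed $\BV$-minimizers with jumps, and De Filippis \cite{DF} found non-Lipschitz minimizers of $\int(1+|\nabla u|^p)^{1/p}\dd x$ for all $p>2$.

For $\mu=3$, $\BV$-minimizers belong to $\W^{1,1}$ and their gradients enjoy a logarithmic gain of integrability, by Bildhauer \cite{Bil02} and Beck and Schmidt \cite{BS}. Together with \cite{Gme}, this makes $\mu=3$ the last exponent for which $\W^{1,1}$-regularity holds. Gradient bounds at $\mu=3$ go back to Ladyzhenskaya and Ural'tseva \cite{LU}, see also \cite{Sim,GMS}, but they require more than bounds on the extreme eigenvalues. A typical additional hypothesis is that $\nabla^2F$ be comparable to $\nabla^2E$ as a quadratic form. Whether $3$-ellipticity alone gives interior regularity was left open in \cite{Bil02}. Bildhauer and Fuchs \cite[Remark 1.4]{BF} record the problem as open even for $n=2$.

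We show that the answer is negative in general, and that it becomes positive under an arbitrarily slight strengthening of the hypothesis. Writing $\lambda^-_A$ for the smallest eigenvalue of a symmetric matrix $A$, we put, for $3$-elliptic $F$,
\[
\lambda_\infty(F):=\liminf_{|z|\to\infty}|z|^3\lambda^-_{\nabla^2F(z)}\in(0,\infty].
\]

\begin{theorem}[Main Theorem]\label{thm:main}\leavevmode
\begin{enumerate}
\item Let $n\geq8$ and $p>1$. There exist a $3$-elliptic integrand $F\in\Co^\infty(\R^n)$ and a datum $u_0\in(\W^{1,1}\cap\Le^\infty)(\B_1)$ such that every $\BV$-minimizer $u$ on $\B_1$ is bounded, is \emph{discontinuous} at every point of a line segment in $\B_1$, and satisfies $\nabla u\notin\Le^p(\B_{1/2})$.
\item Let $n\geq2$ and let $F$ be $3$-elliptic with $\lambda_\infty(F)=\infty$. Then every $\BV$-minimizer $u$ belongs to $\Co^{1,\alpha}_\loc(\Omega)$ for all $\alpha<1$. Moreover, there is a non-decreasing function $\Phi$, depending only on $n$ and $F$, such that
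\[
\|\nabla u\|_{\Le^\infty(\B_{R/2}(x_0))}\leq\Phi\Big(\frac1R\osc_{\B_R(x_0)}u\Big)\qquad\text{whenever }\B_R(x_0)\Subset\Omega.
\]
\end{enumerate}
\end{theorem}

To see in which sense this is sharp, replace the lower bound in \eqref{eq:mu} by $\lambda\,\omega(|z|)(1+|z|)^{-3}|\xi|^2$, with $\omega>0$ non-decreasing. For $n\geq8$, interior gradient estimates hold for all integrands in this class \emph{if and only if $\omega$ is unbounded}. Thus the threshold ellipticity itself gives $\W^{1,1}$-regularity, but it gives neither continuity nor $\W^{1,p}_\loc$-regularity for any fixed $p>1$.

Our second result describes what remains true at the threshold. Let $\Sigma_u$ be the set of points of $\Omega$ in no neighbourhood of which $u$ is Lipschitz, and let
\[
j_u(x):=\lim_{\rho\searrow0}\osc_{\B_\rho(x)}u .
\]

\begin{theorem}\label{thm:threshold}
Let $F$ be $3$-elliptic and let $u$ be a $\BV$-minimizer.
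\begin{enumerate}
\item There is $\gamma_0=\gamma_0(n,c_1,c_2,c_3,\Lambda)>0$ such that
\begin{equation}\label{eq:lineargrowth}
\sup_{\B_R(x_0)}j_u\geq\gamma_0\sqrt{\lambda_\infty(F)}\,R\qquad\text{whenever }x_0\in\Sigma_u\text{ and }\B_R(x_0)\subset\Omega.
\end{equation}
In particular, $\Sigma_u$ is the closure in $\Omega$ of the set of discontinuity points, and continuous minimizers belong to $\Co^{1,\alpha}_\loc(\Omega)$.
\item If $n=2$, then $u\in\Co^{1,\alpha}_\loc(\Omega)$, and Theorem \ref{thm:main}(b) holds with $\Phi(m)=\exp(C(1+m))$, $C=C(F)$.
\end{enumerate}
\end{theorem}

For the Euler--Lagrange equation $\Div\nabla F(\nabla u)=0$, these results have the following consequence.

\begin{corollary}\label{cor:classical}\leavevmode
\begin{enumerate}
\item For $F$ and $p$ as in Theorem \ref{thm:main}(a), there are smooth solutions $u_j$ in $\B_1$ with $\sup_j\|u_j\|_{\Le^\infty(\B_1)}<\infty$ and $\|\nabla u_j\|_{\Le^p(\B_{1/2})}\to\infty$.
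\item For every $n\geq2$ and every $3$-elliptic $F$, the Dirichlet problem on $\B_1$ with continuous boundary values has a solution in $\Co(\overline\B_1)\cap\Co^{1,\alpha}_\loc(\B_1)$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not know whether $3$-elliptic integrands admit singular minimizers for $3\leq n\leq7$. The number $8=1+3+3+1$ comes from our construction, and we claim no relation to the Bernstein problem.
\end{remark}

\subsection{Organization of the paper}
Background material is collected in \S\ref{sec:prelim}, and \S\ref{sec:outline} explains the proofs and their relation to earlier methods. The integrand for Theorem \ref{thm:main}(a) is built in \S\ref{sec:integrand}, and the singular minimizer in \S\ref{sec:minimizer}. The regularity assertions are proved in \S\ref{sec:regularity}, which is independent of \S\S\ref{sec:integrand}--\ref{sec:minimizer}.

\section{Preliminaries}\label{sec:prelim}
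\subsection{General notation}
We write $\B_\rho(a)$ for open balls, $\B_\rho:=\B_\rho(0)$, and $tB$ for the ball concentric with $B$ and of $t$ times its radius. Suprema and oscillations of measurable functions are essential ones, $\fint$ denotes a mean value, and $t_+:=\max\{t,0\}$.

\subsection{Convexity inequalities}
Let $F$ be $3$-elliptic. Convexity and \eqref{eq:growth} give
\begin{equation}\label{eq:stress}
|\nabla F(z)|\leq c_3,\qquad\nabla F(z)\cdot z\geq c_1|z|-c_2-c_3.
\end{equation}
For every $0<\lambda_*<\lambda_\infty(F)$ there is $T\geq1$ such that
\begin{equation}\label{eq:T}
\lambda^-_{\nabla^2F(z)}\geq\lambda_*(T+|z|)^{-3}\qquad\text{for all }z\in\R^n.
\end{equation}
We abbreviate $\DD(z,\xi):=(\nabla F(z)-\nabla F(\xi))\cdot(z-\xi)$.

\begin{lemma}\label{lem:D}
For all $z,\xi\in\R^n$ and with $C=C(c_3,\Lambda)$,
\begin{gather}
\DD(z,\xi)\geq\frac{\lambda_*|z-\xi|^2}{2(T+|\xi|)^2(T+|\xi|+|z-\xi|)},\label{eq:Dlower}\\
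(1+|\xi|)\,|\nabla F(z)-\nabla F(\xi)|^2\leq C\DD(z,\xi).\label{eq:Dcoco}
\end{gather}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:T} and $\int_0^1(a+tb)^{-3}\dd t\geq\frac1{2a^2(a+b)}$. For the second, let $g:=F-F(z)-\nabla F(z)\cdot(\,\cdot-z)\geq0$ and $e:=\nabla g(\xi)$, so that $g(\xi)\leq\DD(z,\xi)$ and $|e|\leq2c_3$. Put $t:=(1+|\xi|)\min\{\frac1{4c_3},\frac1{2\Lambda}\}$. On the segment from $\xi$ to $\xi-te$, the eigenvalues of $\nabla^2g$ are at most $2\Lambda/(1+|\xi|)$. Hence $0\leq g(\xi-te)\leq g(\xi)-\frac t2|e|^2$.
\end{proof}

\subsection{$\BV$-minimizers and weak solutions}
Every minimizing sequence in $u_0+\W^{1,1}_0(\Omega)$ has a subsequence converging in $\Le^1(\Omega)$ to a $\BV$-minimizer, see \cite{GMS,Bil03}. We use the scalar case of the main results of \cite{BS}. The additional structure condition imposed there reduces in this case to a lower bound on $\nabla F(z)\cdot z$, which holds by \eqref{eq:stress}.

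\begin{theorem}[Beck--Schmidt \cite{BS}]\label{thm:BS}
Let $F$ be $3$-elliptic and $u_0\in\W^{1,1}(\Omega)$. Then every $\BV$-minimizer belongs to $\W^{1,1}(\Omega)\cap\Le^\infty_\loc(\Omega)$, and any two of them differ by a constant.
\end{theorem}

We call $u\in(\W^{1,1}_\loc\cap\Le^\infty_\loc)(\Omega)$ a \emph{weak solution} if $\int_\Omega\nabla F(\nabla u)\cdot\nabla\varphi\dd x=0$ for all compactly supported $\varphi\in\W^{1,1}(\Omega)$. By Theorem \ref{thm:BS}, $\BV$-minimizers are weak solutions. The class of weak solutions is invariant under $u\mapsto u(x_0+R\,\cdot)/R$.

Two classical facts will be needed, see \cite{Giu}. First, a locally Lipschitz weak solution belongs to $\W^{2,2}_\loc\cap\Co^{1,\alpha}_\loc$ for all $\alpha<1$, it is smooth if $F$ is, and its directional derivatives solve
\begin{equation}\label{eq:lin}
\Div\big(\nabla^2F(\nabla u)\nabla\partial_eu\big)=0.
\end{equation}
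Second, smooth boundary values on a ball satisfy the bounded slope condition, and so they are attained by a Lipschitz weak solution.

If two weak solutions $u,\tilde u$ are continuous on a closed ball $\overline B$, then
\begin{equation}\label{eq:comparison}
\max_{\overline B}|u-\tilde u|=\max_{\partial B}|u-\tilde u|.
\end{equation}
This follows by testing with $(\pm(u-\tilde u)-k)_+$ for $k>\max_{\partial B}|u-\tilde u|$.

\begin{lemma}\label{lem:approx}
Let $u\in(\W^{1,1}\cap\Le^\infty)(B)$ be a weak solution in a ball $B$. Then there are Lipschitz weak solutions $u_j$ in $B$ with $\inf u\leq u_j\leq\sup u$ and $\nabla u_j\to\nabla u$ a.e. If $u\in\Co(\overline B)$, then also $u_j\to u$ uniformly.
\end{lemma}
\begin{proof}
Mollify the trace of $u$ on $\partial B$, and let $u_j$ be the Lipschitz solutions with these boundary values. The bounds and the last assertion follow from \eqref{eq:comparison}. By Gagliardo's theorem, there are $g_j\in\W^{1,1}(B)$ with $u_j-u-g_j\in\W^{1,1}_0(B)$ and $\|\nabla g_j\|_{\Le^1}\to0$. Therefore $\int_B\DD(\nabla u_j,\nabla u)\dd x\leq2c_3\|\nabla g_j\|_{\Le^1}\to0$. By \eqref{eq:Dlower}, a subsequence of $(\nabla u_j)$ converges a.e.
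\end{proof}

\section{Previous approaches and outline of the proofs}\label{sec:outline}
This section is only meant as orientation, and nothing in it is used later.

\subsection{Available methods at the threshold}
For $\mu<3$, one combines the Caccioppoli inequality for \eqref{eq:lin} with the boundedness of $u$ and gains a fixed power of $|\nabla u|$ in each step \cite{Bil02}. At $\mu=3$ this power is zero. The arguments for the minimal surface equation and its relatives \cite{BDM,LU,Sim} compensate by a Sobolev inequality on the graph. They need the ellipticity in the directions orthogonal to $\nabla u$ to be of full size $|\nabla u|^{-1}$. Maximum principle arguments such as Korevaar's \cite{Kor} differentiate the coefficients $\nabla^2F$. Neither is available under \eqref{eq:mu} alone.

The singular minimizers of \cite{Gme,DF} do not survive at the threshold either. Their gradients behave like the distance to a hyperplane raised to the power $-2/(\mu-1)$, which is not integrable for $\mu=3$.

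\subsection{Strategy for Theorem \ref{thm:main}(a)}
We trap a minimizer between a subsolution and a supersolution that live on the two sides of the cone
\[
\{x_n=|x''|-|x'|\},\qquad x',x''\in\R^3.
\]
Barriers on the two sides of a cone are familiar from Bombieri, De Giorgi and Giusti \cite{BDG}. The idea of designing an integrand along the gradient image of a given function is also used in \cite{MS,Moo,Gme}.

Our subsolution tends to $-\infty$ at almost every point of the cone, but it stays above $\kappa x_1$ in a conical region above the $x_1$-axis. This is possible if the leading part of the stress points along the rays of the cone in the $x'$-directions and thereby spreads over two-dimensional spheres. The supersolution is a mirror image, with $x'$ and $x''$ exchanged and $\kappa x_1$ replaced by $-\kappa x_1$.

The two barriers thus need different integrands. We let the sign of $\partial_1u=\pm\kappa$ switch between them. The upper bound in \eqref{eq:mu} allows $F$ to change by an amount of order $|z|^{-1}$ in a non-affine way over a bounded range of $z_1$. A term of order $|z|^{-1}$ is also just large enough to dominate one whose Hessian is of order $|z|^{-3}$. These two orders match precisely at $\mu=3$.

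\subsection{Strategy for the regularity results}
We double the variables, in the spirit of Ishii and Lions \cite{IL}, but in integral form. Testing the equations for two translates of $u$ with $e^{K(u(y)-u(x))}$ shows that the mean of $\exp(K\osc_{\B_\rho(a)}u)$ over the centres $a$ decays like a large power of $\rho$, up to an error of order $1/\rho$. Taking $K$ proportional to $\log(1/\rho)$ leads to the modulus of continuity $\log^{-4}(1/\rho)$. This modulus makes the set $\{\partial_eu>L/2\}$ so thin that a Poincar\'e inequality overcomes the ellipticity ratio $L^2$.

\section{Construction of the $3$-elliptic integrand $F$}\label{sec:integrand}
Let $n\geq8$. We split vectors as
\[
z=(z_1,z',z'',z''',z_n)\in\R\times\R^3\times\R^3\times\R^{n-8}\times\R
\]
and fix parameters
\begin{equation}\label{eq:parameters}
0<\beta\leq\frac13,\qquad\theta:=\frac\beta{1+\beta}\leq\frac14,\qquad\kappa:=\frac\beta{100}.
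\end{equation}
In this section and the next, constants $c,C>0$ may depend on $n$ and $\beta$. The gradients of the subsolution will lie in
\[
\mathcal C:=\big\{z\colon z_1=\kappa,\ \ E(z)<2z_n,\ \ \tfrac12z_n\leq|z'|\leq z_n,\ \ |z''|\leq z_n\big\}.
\]
We begin with a $3$-elliptic integrand which is as flat as possible on $\mathcal C$.

\begin{lemma}\label{lem:F0}
There is a $3$-elliptic $F_0\in\Co^\infty(\R^n)$, depending only on $|z|$ and $z_n$, such that $|\nabla^2F_0(z)|\leq Cz_n^{-3}$ whenever $E(z)\leq2z_n$.
\end{lemma}
\begin{proof}
Let $g(t):=\frac12(t+\sqrt{t^2+4})$. Then $g(t)\geq t_+$, $c(1+|t|)^{-2}\leq g'(t)\leq1$ and $g''(t)=2(t^2+4)^{-3/2}$. Moreover, $g'(t)\leq C(1+|t|)^{-2}$ for $t\leq0$. Define
\[
F_0(z):=z_n+\int_3^4g(P_k(z))\dd k,\qquad P_k(z):=E(z)-kz_n.
\]
Distinguishing the signs of $z_n$, we find $\frac14E\leq F_0\leq CE$. Next,
\begin{equation}\label{eq:HessF0}
\nabla^2F_0=\int_3^4g'(P_k)\nabla^2E+g''(P_k)\nabla P_k\otimes\nabla P_k\dd k.
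\end{equation}
If $E\leq2z_n$, then $P_k\leq-z_n$, which gives the last assertion.

For the upper bound in \eqref{eq:mu}, it suffices to show $\int_3^4g''(P_k)\dd k\leq C/E$. If $|z_n|\leq E/8$, this follows from $P_k\geq E/2$. Otherwise, the integral is at most $|z_n|^{-1}\int_\R g''\dd t\leq8/E$.

For the lower bound, let $\xi\in\R^n$, $a:=z\cdot\xi/E$ and $b:=(|\xi|^2-a^2)^{1/2}$. Then $\langle\nabla^2E\,\xi,\xi\rangle=b^2/E$ and $|\xi-az/E|\leq b$, and so
\[
|\nabla P_k\cdot\xi-aP_k/E|=k|\xi_n-az_n/E|\leq4b.
\]
The set of $k\in[3,4]$ with $|P_k|<E/32$ is empty if $|z_n|\leq E/8$, and has length at most $\frac12$ otherwise. For the remaining $k$, we obtain $|\xi|^2\leq C(b^2+|\nabla P_k\cdot\xi|^2)$. Since $|P_k|\leq5E$, we have $g'(P_k)\geq cE^{-2}$ and $g''(P_k)\geq cE^{-3}$. Hence \eqref{eq:HessF0} yields $\langle\nabla^2F_0\,\xi,\xi\rangle\geq cE^{-3}|\xi|^2$.
\end{proof}

To define the main part of $F$, we need a smooth maximum of $|z'|$ and $E(z)/8$. Choose an even convex $\chi\in\Co^\infty(\R)$ with $\chi(t)=|t|$ for $|t|\geq\frac13$, and put
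\[
M(a,b):=\frac{a+b}2\Big(1+\chi\Big(\frac{a-b}{a+b}\Big)\Big)\quad(a\geq0,\ b>0),\qquad N(z):=M\big(|z'|,E(z)/8\big).
\]
The function $M$ is convex and $1$-homogeneous. It equals $a$ if $a\geq2b$ and $b$ if $b\geq2a$, and so it is non-decreasing in both variables. Therefore $N$ is smooth and convex, with $|\nabla N|\leq C$, $|\nabla^2N|\leq C/E$ and $N\geq E/8$. Furthermore,
\begin{equation}\label{eq:N}
N(z)=|z'|\ \text{ near }\mathcal C,\qquad N(z)\leq z_n\ \text{ if }|z'|\leq z_n\text{ and }E(z)\leq2z_n.
\end{equation}
Let $\psi\in\Co^\infty(\R)$ be convex with $\psi=0$ on $(-\infty,0]$ and $\psi'=1$ on $[\kappa/2,\infty)$. We set
\begin{equation}\label{eq:F1}
F_1(z):=\int_1^2\!\int_0^1\psi(\ell_{\alpha,t}(z))\dd t\dd\alpha,\qquad\ell_{\alpha,t}(z):=z_1+\alpha t^\theta(N(z)-z_n)-tz_n.
\end{equation}

\begin{lemma}\label{lem:F1}
The function $F_1$ is smooth and convex, with $0\leq F_1\leq CE$ and $|\nabla^2F_1|\leq C/E$.
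\end{lemma}
\begin{proof}
Only the Hessian bound needs a proof. Since $|\nabla\ell_{\alpha,t}|\leq C$ and $|\nabla^2\ell_{\alpha,t}|\leq C/E$, it suffices to show that the area $m(z)$ of
\[
\{(\alpha,t)\in(1,2)\times(0,1)\colon0\leq\ell_{\alpha,t}(z)\leq1\}
\]
is at most $C/E(z)$. Let $\zeta:=z_n-N(z)$. As $E/8\leq|\zeta|+|z_n|$, it is enough to prove both $m\leq C/|\zeta|$ and $m\leq C/|z_n|$.

For fixed $t$, the admissible $\alpha$ form a set of length at most $(t^\theta|\zeta|)^{-1}$. Integrating in $t$ gives the first bound. For the second, let $z_n\neq0$ and consider the interval
\[
Y:=\big\{t\in(0,1)\colon\tfrac14|z_n|\leq\theta t^{\theta-1}|\zeta|\leq2|z_n|\big\}.
\]
The set $(0,1)\setminus Y$ consists of at most two intervals, on which $|\partial_t\ell_{\alpha,t}|=|\alpha\theta t^{\theta-1}\zeta+z_n|\geq\frac12|z_n|$. They contribute at most $4/|z_n|$ to $m$. The contribution of $Y$ is at most
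\[
\int_Y\frac{\mathrm dt}{t^\theta|\zeta|}\leq\frac{4\theta}{|z_n|}\int_Y\frac{\mathrm dt}t\leq\frac{4\theta}{|z_n|}\,\frac{\log8}{1-\theta}.\qedhere
\]
\end{proof}

Finally, let $I$ be the orthogonal involution $Iz:=(-z_1,-z'',-z',-z''',z_n)$. With a number $\varepsilon>0$ to be fixed in Proposition \ref{prop:sub}, we define
\begin{equation}\label{eq:F}
F:=F_1+F_1\circ I+\varepsilon F_0.
\end{equation}

\begin{proposition}\label{prop:F}
The integrand $F$ is smooth and $3$-elliptic, $F\circ I=F$, and $\nabla F=\nabla F_1+\varepsilon\nabla F_0$ on $\mathcal C$.
\end{proposition}
\begin{proof}
The first assertions follow from Lemmas \ref{lem:F0} and \ref{lem:F1}. If $z\in\mathcal C$, then $N(Iz)\leq z_n$ by \eqref{eq:N}. Hence $\ell_{\alpha,t}(Iz)\leq-\kappa$ for all $\alpha$ and $t$, and so $\nabla F_1(Iz)=0$.
\end{proof}

\section{Construction of a discontinuous minimizer}\label{sec:minimizer}
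\subsection{The subsolution}
For $x=(x_1,x',x'',x''',x_n)$, put
\[
r:=|x'|,\qquad s:=|x''|,\qquad h:=x_n+r,\qquad D:=\{h>s\},\qquad Z:=\{r=0\}.
\]
On $D$, we define $\rho:=h-s^2/h\in(0,h]$, $q:=r/\rho$ and
\begin{equation}\label{eq:w}
w(x):=\kappa x_1+4\rho-r^{1+\beta}\rho^{-\beta}.
\end{equation}
This function is smooth on $D\setminus Z$. Below, $\partial_r$ and $\partial_h$ refer to the independent variables $(r,s,h)$. Note that $\partial_h\rho=1+s^2/h^2\in[1,2)$. With
\begin{equation}\label{eq:vzeta}
v:=(4+\beta q^{1+\beta})\,\partial_h\rho,\qquad\zeta:=(1+\beta)q^\beta,
\end{equation}
we have
\begin{equation}\label{eq:gradw}
\nabla w=\Big(\kappa,\ (v-\zeta)\frac{x'}r,\ -(4+\beta q^{1+\beta})\frac{2x''}h,\ 0,\ v\Big).
\end{equation}

\begin{lemma}\label{lem:w}
On $D\setminus Z$, we have $\nabla w\in\mathcal C$ and $|\nabla^2w|\leq Cv(\frac1r+\frac1\rho)$.
\end{lemma}
\begin{proof}
Young's inequality gives $0<\zeta\leq\frac\beta2q^{1+\beta}+2^\beta\leq\frac v2$. Since $2s/h\leq\partial_h\rho$, the third entry of \eqref{eq:gradw} has modulus at most $v$. Thus $E(\nabla w)^2\leq2+3v^2<4v^2$, and $\nabla w\in\mathcal C$.

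As a function of $(r,\rho)$, the expression $4\rho-r^{1+\beta}\rho^{-\beta}$ has first derivatives bounded by $v$ and second derivatives bounded by $Cv(\frac1r+\frac1\rho)$. As functions of $x$, both $r$ and $\rho$ have bounded gradients, and their Hessians are bounded by $C(\frac1r+\frac1h)$. The chain rule and $h\geq\rho$ complete the proof.
\end{proof}

The following computation is the core of the example.

\begin{proposition}\label{prop:sub}
If $\varepsilon=\varepsilon(n,\beta)>0$ in \eqref{eq:F} is sufficiently small, then $\Div\nabla F(\nabla w)\geq0$ in $D\setminus Z$.
\end{proposition}
\begin{proof}
\emph{Step 1. The stress.} By \eqref{eq:N} and \eqref{eq:gradw},
\[
\ell_{\alpha,t}(\nabla w)=\kappa-\alpha t^\theta\zeta-tv,\qquad\nabla\ell_{\alpha,t}(\nabla w)=e_1+\alpha t^\theta(e_r-e_n)-te_n,
\]
where $e_r:=(0,x'/r,0,0,0)$. For $\alpha\in[1,2]$ and $\tau\in[0,\kappa/2]$, let $t_*=t_*(x;\alpha,\tau)\in(0,1)$ be the unique solution of
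\begin{equation}\label{eq:tstar}
\alpha t_*^\theta\zeta+t_*v=\kappa-\tau.
\end{equation}
It is smooth in $x$ and depends on $x$ only through $(r,s,h)$. We have $\ell_{\alpha,t}(\nabla w)>\tau$ if and only if $t<t_*$. Writing $\psi'(\ell)=\int_{\{\tau<\ell\}}\psi''(\tau)\dd\tau$ and integrating in $t$ first, we get
\begin{equation}\label{eq:average}
\nabla F_1(\nabla w)=\int_1^2\!\int_0^{\kappa/2}\sigma_{\alpha,\tau}\,\psi''(\tau)\dd\tau\dd\alpha,\qquad\sigma_{\alpha,\tau}:=t_*e_1+G(e_r-e_n)-He_n,
\end{equation}
with $G:=\frac\alpha{1+\theta}t_*^{1+\theta}$ and $H:=\frac12t_*^2$. On functions of $(r,s,h)$, we have $e_r\cdot\nabla=\partial_r+\partial_h$ and $e_n\cdot\nabla=\partial_h$. Since $\Div e_r=2/r$,
\begin{equation}\label{eq:div}
\Div\sigma_{\alpha,\tau}=\frac{2G}r+\partial_rG-\partial_hH.
\end{equation}

\emph{Step 2. Positivity of \eqref{eq:div}.} Let $\partial$ be $\partial_r$ or $\partial_h$. Differentiating \eqref{eq:tstar} shows that $-\partial\log t_*$ is a convex combination of $\theta^{-1}\partial\log\zeta$ and $\partial\log v$, with weights proportional to $\theta\alpha t_*^\theta\zeta$ and $t_*v$. By \eqref{eq:vzeta},
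\[
\theta^{-1}\partial_r\log\zeta=\frac{1+\beta}r,\qquad0\leq\partial_r\log v\leq\frac{1+\beta}r.
\]
As $(1+\theta)(1+\beta)=1+2\beta\leq\frac53$, it follows that $\partial_rG\geq-\frac53G/r$.

Using $\partial_h\rho\leq2$ and $|\partial_h^2\rho|/\partial_h\rho\leq1/h\leq1/\rho$, we similarly find
\[
|\theta^{-1}\partial_h\log\zeta|\leq\frac{2(1+\beta)}\rho,\qquad|\partial_h\log v|\leq\frac{2(1+\beta)+1}\rho\leq\frac4\rho.
\]
Moreover, \eqref{eq:tstar} gives $t_*q^{1+\beta}\leq t_*v/\beta\leq\frac1{100}$. Because $1-\theta=\frac1{1+\beta}\geq\frac34$, we obtain $t_*^{1-\theta}q\leq100^{-3/4}<\frac1{30}$. Consequently,
\[
|\partial_hH|\leq\frac{4t_*^2}\rho=4\,(t_*^{1-\theta}q)\,\frac{t_*^{1+\theta}}r\leq\frac4{30}\cdot\frac54\cdot\frac Gr=\frac G{6r}.
\]
Inserting both estimates into \eqref{eq:div}, we arrive at $\Div\sigma_{\alpha,\tau}\geq G/(6r)$.

\emph{Step 3. Conclusion.} By \eqref{eq:vzeta}, $v$ is comparable to $(1+q)^{1+\beta}$. Hence $\zeta\leq Cv^\theta$ and $v^{1-\theta}\geq c(1+q)$. From \eqref{eq:tstar} we infer $\kappa/2\leq C(t_*v)^\theta+t_*v$, that is, $t_*\geq c/v$. Thus $G\geq cv^{-1-\theta}\geq cv^{-2}(1+q)$, and \eqref{eq:average} gives
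\[
\Div\nabla F_1(\nabla w)\geq cv^{-2}\Big(\frac1r+\frac1\rho\Big).
\]
On the other hand, Lemmas \ref{lem:F0} and \ref{lem:w} yield $|\Div\nabla F_0(\nabla w)|\leq Cv^{-2}(\frac1r+\frac1\rho)$. In view of Proposition \ref{prop:F}, the proof is complete.
\end{proof}

\subsection{The barriers and the minimizer}
We fix $\varepsilon$ as in Proposition \ref{prop:sub}. Let $J:=-I$, so that $Jx=(x_1,x'',x',x''',-x_n)$. On $\B_1$, define
\[
\underline u:=\begin{cases}\max\{w,-7\}&\text{in }D,\\-7&\text{elsewhere},\end{cases}\qquad\overline u:=-\underline u\circ J.
\]

\begin{lemma}\label{lem:barriers}
We have $\underline u,\overline u\in\W^{1,1}(\B_1)$ and $-7\leq\underline u\leq\overline u\leq7$. For all $0\leq\varphi\in\W^{1,1}_0(\B_1)$,
\begin{equation}\label{eq:subsuper}
\int_{\B_1}\nabla F(\nabla\underline u)\cdot\nabla\varphi\dd x\leq0\leq\int_{\B_1}\nabla F(\nabla\overline u)\cdot\nabla\varphi\dd x.
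\end{equation}
\end{lemma}
\begin{proof}
In $D\cap\B_1$ we have $w\leq\kappa+4\sqrt2<7$. The sets $D=\{x_n>s-r\}$ and $JD=\{x_n<s-r\}$ are disjoint. So at each point either $\underline u=-7$ or $\overline u=7$, and the ordering follows.

Since $\rho\leq2(h-s)$, $w$ tends to $-\infty$ at all points of $\partial D\setminus Z$. Hence $\underline u$ is locally Lipschitz in $\B_1\setminus Z$. Lemma \ref{lem:w} gives $|\nabla\underline u|\leq2\partial_n\underline u$ a.e. Integrating along vertical lines and using $|\underline u|\leq7$, we see that $\nabla\underline u$ is integrable. As $Z$ has codimension three, almost all lines parallel to a coordinate axis miss it, and so $\underline u\in\W^{1,1}(\B_1)$.

Let $\sigma:=\nabla F(\nabla\underline u)-\nabla F(0)$. This field is bounded, vanishes a.e. on $\{\underline u=-7\}$ and satisfies $\sigma\cdot\nabla\underline u\geq0$. Let $0\leq\varphi\in\Co^\infty_c(\B_1\setminus Z)$ and $\eta_k:=\min\{1,(k(\underline u+7)-1)_+\}$. The function $\varphi\eta_k$ is Lipschitz and compactly supported in the open set $\{w>-7\}\cap(D\setminus Z)$. By Proposition \ref{prop:sub},
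\[
\int\eta_k\,\sigma\cdot\nabla\varphi\dd x=-\int\varphi\eta_k\Div\sigma\dd x-\int\varphi\,\sigma\cdot\nabla\eta_k\dd x\leq0.
\]
Letting $k\to\infty$ proves the first inequality in \eqref{eq:subsuper} for these $\varphi$. They are dense in the non-negative cone of $\W^{1,1}_0(\B_1)$, again because $Z$ has codimension three. The second inequality follows from the first, since $\nabla\overline u=I(\nabla\underline u)\circ J$ and $\nabla F(Iz)=I\nabla F(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Choose $\beta$ in \eqref{eq:parameters} so small that $(p-1)(1+1/\beta)>6$. Let $F$ be as above and $u_0:=\underline u$.

\emph{Step 1. A minimizer between the barriers.} Let $\tilde u\in u_0+\W^{1,1}_0(\B_1)$ and $\varphi:=(\underline u-\tilde u)_+$. By convexity and \eqref{eq:subsuper},
\[
\int_{\B_1}F(\nabla\tilde u)-F(\nabla\max\{\tilde u,\underline u\})\dd x\geq-\int_{\B_1}\nabla F(\nabla\underline u)\cdot\nabla\varphi\dd x\geq0.
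\]
In the same way, taking the minimum with $\overline u$ does not increase the energy. Hence there is a minimizing sequence between $\underline u$ and $\overline u$, and thus a $\BV$-minimizer $u$ with $\underline u\leq u\leq\overline u$. By Theorem \ref{thm:BS}, $u\in\W^{1,1}(\B_1)$ and all other $\BV$-minimizers differ from $u$ by constants. It therefore suffices to consider $u$.

\emph{Step 2. Discontinuity.} If $x_n>2(r+s)$, then $\rho\geq\frac34h\geq r$, and so $w\geq\kappa x_1$. By symmetry,
\[
u\geq\kappa x_1\ \text{ a.e. in }\B_1\cap\{x_n>2(r+s)\},\qquad u\leq-\kappa x_1\ \text{ a.e. in }\B_1\cap\{x_n<-2(r+s)\}.
\]
Both sets have positive density at the points $x_1e_1$ with $0<x_1<1$. Hence none of these points is a Lebesgue point of $u$, and $j_u(x_1e_1)\geq2\kappa x_1$.

\emph{Step 3. Failure of higher integrability.} For small $R>0$, put $l:=(16/\kappa)^{1/\beta}(2R)^{1+1/\beta}$. Consider the vertical lines with $\frac18<x_1<\frac14$, $R<r,s<2R$ and $|x'''|<\frac18$. At the height $x_n=s-r+l$ we have $\rho\geq l$, and so
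\[
\underline u\geq\frac\kappa8-(2R)^{1+\beta}l^{-\beta}=\frac\kappa{16}.
\]
By symmetry, $\overline u\leq-\frac\kappa{16}$ at the height $x_n=s-r-l$. On almost every such line, $u$ is absolutely continuous and thus increases by at least $\frac\kappa8$ over a length $2l$. H\"older's inequality and Fubini's theorem give
\[
\int_{\B_{1/2}}|\nabla u|^p\dd x\geq c(n,p,\beta)\,R^6\,l^{1-p}.
\]
The right-hand side is a multiple of $R^{6-(p-1)(1+1/\beta)}$, and it tends to infinity as $R\searrow0$.
\end{proof}

Corollary \ref{cor:classical}(a) follows by applying Lemma \ref{lem:approx} and Fatou's lemma to this minimizer.

\section{Regularity at and below the threshold}\label{sec:regularity}
From now on, $n\geq2$, $F$ is any $3$-elliptic integrand, and $\lambda_*,T$ are as in \eqref{eq:T}. Constants $c,C$ depend only on $n,c_1,c_2,c_3,\Lambda$, and it is essential that they do \emph{not} depend on $\lambda_*$ or $T$. Constants $c_*,C_*$ may depend on $n$, $F$ and $\lambda_*$. We let $u$ be a weak solution in $\Omega$ and write $\sigma:=\nabla F(\nabla u)$.

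\subsection{Estimates on a single ball}
Let $K>0$, let $B$ be a ball of radius $\rho$ with $2B\Subset\Omega$, and put $f^\pm:=e^{\pm Ku}$.

\begin{lemma}\label{lem:moser}
If $K\rho\leq1$, then
\[
K\rho\fint_Bf^\pm|\nabla u|\dd x\leq C\fint_{2B}f^\pm\dd x\qquad\text{and}\qquad\sup_{B/2}f^\pm\leq C\fint_Bf^\pm\dd x.
\]
\end{lemma}
\begin{proof}
Let $f=f^\pm$, $k\geq1$, and let $\eta\geq0$ be a Lipschitz cut-off function. Testing the equation with $\eta f^k$ and using \eqref{eq:stress}, we get
\[
c_1\int\eta|\nabla f^k|\dd x\leq(c_2+c_3)kK\int\eta f^k\dd x+c_3\int|\nabla\eta|f^k\dd x.
\]
The case $k=1$ gives the first assertion. Sobolev's inequality now yields $\|\eta f^k\|_{\Le^{n/(n-1)}}\leq C\int(k\eta/\rho+|\nabla\eta|)f^k\dd x$, and Moser's iteration gives the second.
\end{proof}

We introduce the quantities
\begin{align*}
Q_B&:=\fint_B\fint_Be^{K(u(y)-u(x))}\dd y\dd x,\qquad\qquad O_B:=\exp\Big(K\osc_{2B}u\Big),\\
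D_B&:=\fint_B\fint_Be^{K(u(y)-u(x))}\,\DD(\nabla u(y),\nabla u(x))\dd y\dd x,\\
S_B&:=\fint_B\fint_Be^{K(u(y)-u(x))}\,|\sigma(y)-\sigma(x)|\dd y\dd x.
\end{align*}

\begin{lemma}\label{lem:ball}
There is $\kappa_*=\kappa_*(n,F,\lambda_*)\in(0,1]$ such that, if $K\rho\leq\kappa_*$, then
\begin{equation}\label{eq:cost}
S_B\leq C\big(\lambda_*^{-1/2}D_B+\lambda_*^{1/2}K\rho\,O_B+1\big)
\end{equation}
and, for every $\varepsilon\in(0,1)$ and with $C_\varepsilon=C_\varepsilon(\varepsilon,n,c_1,c_2,c_3,\Lambda)$,
\begin{equation}\label{eq:gain}
Q_B\leq\varepsilon O_B+C_\varepsilon\Big(1+\frac{D_B}{\lambda_*K\rho}\Big).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1. Preparations.} Since $S_B\leq2c_3Q_B$, we may assume $Q_B>4$. Let $P^\pm:=\fint_Bf^\pm\dd x$, let $\nu^\pm$ be the probability measures on $B$ with densities proportional to $f^\pm$, and put
\[
V^\pm:=\int|\nabla u|\dd\nu^\pm,\qquad\vartheta:=\frac{Q_B}{O_B}=\frac{P^+}{\sup_{2B}f^+}\cdot\frac{P^-}{\sup_{2B}f^-}.
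\]
Both factors are at most $1$, and so each is at least $\vartheta$. Therefore $U:=\{x\in B\colon f^-\geq P^-/2\}$ satisfies
\begin{equation}\label{eq:U}
|U|\geq\frac\vartheta2|B|,\qquad f^+\leq\frac2{P^-}=\frac{2P^+}{Q_B}\leq\frac{P^+}2\quad\text{on }U.
\end{equation}
We apply the Sobolev--Poincar\'e inequality to $f^+$, noting that $\fint_B|\nabla f^+|\dd x=KP^+V^+$. Together with Lemma \ref{lem:moser}, this gives
\begin{equation}\label{eq:V}
K\rho V^+\geq c\,\vartheta^{1-1/n},\qquad K\rho V^\pm\leq C/\vartheta.
\end{equation}
For $\xi\in\R^n$, let $\Delta(\xi):=\int\DD(\nabla u,\xi)\dd\nu^+$ and $m(\xi):=\int|\nabla u-\xi|\dd\nu^+$. Then $\int\Delta(\nabla u)\dd\nu^-=D_B/Q_B$. The function $b\mapsto b^2/(a+b)$ is convex and increasing on $[0,\infty)$, so \eqref{eq:Dlower} and Jensen's inequality yield
\begin{equation}\label{eq:Delta}
\Delta(\xi)\geq\frac{\lambda_*m(\xi)^2}{2(T+|\xi|)^2(T+|\xi|+m(\xi))}.
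\end{equation}

\emph{Step 2. Proof of \eqref{eq:cost}.} If $\vartheta\leq\lambda_*^{1/2}K\rho$, then \eqref{eq:cost} follows from $S_B\leq2c_3\vartheta O_B$. Otherwise, \eqref{eq:V} gives $V^+\geq c_*(K\rho)^{-1/n}\geq4T^2$, provided that $\kappa_*$ is small.

For $|\xi|\leq V^+/4$, we then have $m(\xi)\geq\frac34V^+$, $T+|\xi|\leq\frac12V^+$ and $(T+|\xi|)^2\leq\frac12V^+(1+|\xi|)$. Thus \eqref{eq:Delta} gives $\Delta(\xi)\geq\frac25\lambda_*/(1+|\xi|)$ for such $\xi$. It follows that
\[
\frac1{1+|\xi|}\leq\frac4{V^+}+\frac{3\Delta(\xi)}{\lambda_*}\qquad\text{for all }\xi\in\R^n.
\]
By \eqref{eq:Dcoco} and Young's inequality,
\[
|\nabla F(z)-\nabla F(\xi)|\leq C\Big(\lambda_*^{-1/2}\DD(z,\xi)+\frac{\lambda_*^{1/2}}{1+|\xi|}\Big).
\]
We insert $z=\nabla u(y)$ and $\xi=\nabla u(x)$, integrate with respect to $\nu^+$ in $y$ and $\nu^-$ in $x$, and obtain
\[
S_B\leq C\big(\lambda_*^{-1/2}D_B+\lambda_*^{1/2}Q_B/V^+\big).
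\]
By \eqref{eq:V} and $\vartheta\leq1$, we have $Q_B/V^+\leq CK\rho\,O_B$. This proves \eqref{eq:cost}.

\emph{Step 3. Proof of \eqref{eq:gain}.} We may assume $\vartheta>\varepsilon$ and $\kappa_*\leq1/T$. By \eqref{eq:V}, the number $V:=C/(\varepsilon K\rho)$ is an upper bound for $V^+$, $V^-$ and $T$. Chebyshev's inequality for $\nu^-$ provides a value $\xi$ of $\nabla u$ with
\[
|\xi|\leq3V,\qquad\Delta(\xi)\leq3D_B/Q_B.
\]
Since $m(\xi)\leq4V$, \eqref{eq:Delta} gives
\begin{equation}\label{eq:mupper}
\lambda_*m(\xi)^2\leq CV^3D_B/Q_B.
\end{equation}
Let $a$ be the centre of $B$, let $g(y):=f^+(y)e^{-K\xi\cdot(y-a)}$, and put $\Gamma:=e^{3KV\rho}=e^{3C/\varepsilon}$. Then $f^+/\Gamma\leq g\leq\Gamma f^+$ on $B$. If $Q_B\leq4\Gamma^2$, then \eqref{eq:gain} is clear. Otherwise, the mean value of $g$ on $B$ is at least $P^+/\Gamma$, whereas $g\leq P^+/(2\Gamma)$ on $U$ by \eqref{eq:U}. As $\nabla g=Kg(\nabla u-\xi)$, Poincar\'e's inequality shows that
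\[
\frac\varepsilon2\cdot\frac{P^+}{2\Gamma}\leq C\rho\fint_B|\nabla g|\dd y\leq CK\rho\,\Gamma P^+m(\xi).
\]
Hence $m(\xi)\geq(C_\varepsilon K\rho)^{-1}$. Inserting this into \eqref{eq:mupper}, we find $\lambda_*K\rho\,Q_B\leq C_\varepsilon D_B$, and \eqref{eq:gain} follows.
\end{proof}

\subsection{A logarithmic modulus of continuity}
\begin{proposition}\label{prop:modulus}
There is $\gamma=\gamma(n,c_1,c_2,c_3,\Lambda)>0$ with the following property. Put $\delta:=\gamma\sqrt{\lambda_*}$, and let $u$ be a weak solution in $\B_1$ such that, for some $0<\rho_0\leq\frac1{16}$,
\begin{equation}\label{eq:hyp}
\osc_{\B_{\rho_0}(a)}u\leq\frac\delta4\qquad\text{for all }a\in\B_{7/8}.
\end{equation}
Then, with $C_0=C_0(n,F,\lambda_*,\rho_0)$,
\begin{equation}\label{eq:modulus}
\osc_{\B_\rho(a)}u\leq C_0\log^{-4}(1/\rho)\qquad\text{for all }a\in\B_{1/2}\text{ and }0<\rho\leq\rho_0.
\end{equation}
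\end{proposition}
\begin{proof}
Let $s:=162(n+2)$. Suppose that $\frac12\leq r\leq\frac78$, $0<M\leq\delta/4$, $k\geq3$ is an integer, and
\begin{equation}\label{eq:induction}
\osc_{\B_{4^{-k}}(a)}u\leq M\qquad\text{for all }a\in\B_r.
\end{equation}
Put $K:=sk\log4/M$, and assume that $1\leq K\leq\kappa_*4^k$. We claim that, if $k\geq k_*(n,F,\lambda_*)$, then
\begin{equation}\label{eq:claim}
\osc_{\B_{4^{-3k}}(a)}u\leq\frac M{81}\qquad\text{for all }a\in\B_{r-M/\delta-4^{-k}}.
\end{equation}

\emph{Step 1. Doubling the variables.} Let $r':=r-M/\delta$ and
\[
\eta(a):=\big(e^{-K\delta(|a|-r')_+}-e^{-KM}\big)_+.
\]
Then $\eta=0$ outside $\B_r$, $\eta\geq\frac12$ on $\B_{r'}$, and $|\nabla\eta|\leq K\delta(\eta+e^{-KM})$. Let $2\rho\leq4^{-k}$ and $b,b'\in\B_\rho$. We test the equations for $u(\,\cdot+b)$ and $u(\,\cdot+b')$ with
\[
a\mapsto\eta(a)\,e^{K(u(a+b)-u(a+b'))},
\]
subtract them, and average over $b$ and $b'$. With $B=\B_\rho(a)$, this gives
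\[
K\int\eta D_B\dd a\leq\int|\nabla\eta|S_B\dd a,
\]
and both sides are finite. By \eqref{eq:induction}, $S_B\leq2c_3e^{KM}$ for $a\in\B_r$. Using \eqref{eq:cost}, we obtain
\[
\int\eta D_B\dd a\leq\delta\int\eta S_B\dd a+C\delta\leq C\gamma\int\eta D_B\dd a+C\gamma\lambda_*K\rho\int\eta O_B\dd a+C\delta.
\]
If $C\gamma\leq\frac12$, the first term on the right can be absorbed.

\emph{Step 2. Decay.} Define
\[
\mathcal E(\rho):=\int\eta(a)\exp\Big(K\osc_{\B_\rho(a)}u\Big)\dd a.
\]
Lemma \ref{lem:moser} shows that $\exp(K\osc_{B/2}u)\leq CQ_B$. Hence \eqref{eq:gain}, Step 1 and $K\geq1$ imply
\[
\mathcal E(\rho/2)\leq(C\varepsilon+C_\varepsilon\gamma)\,\mathcal E(2\rho)+\frac{C_\varepsilon C_*}\rho.
\]
We fix first $\varepsilon$ and then $\gamma$ such that $C\varepsilon+C_\varepsilon\gamma\leq4^{-s}$. Thus $\mathcal E(\rho/4)\leq4^{-s}\mathcal E(\rho)+C_*/\rho$ for all $\rho\leq4^{-k}$. By \eqref{eq:induction}, $\mathcal E(4^{-k})\leq|\B_1|e^{KM}=|\B_1|4^{sk}$. After $k$ iterations, we arrive at $\mathcal E(4^{-2k})\leq C_*4^{2k}$.

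Now let $a_0\in\B_{r'-4^{-k}}$, and let $B_0$ be the ball of radius $\frac124^{-2k}$ centred at $a_0$. For $a\in B_0$, we have $B_0\subset\B_{4^{-2k}}(a)$ and $\eta(a)\geq\frac12$. Therefore, for $k\geq k_*$,
\[
\exp\Big(K\osc_{B_0}u\Big)\leq C_*4^{2k(n+1)}\leq4^{2k(n+2)}.
\]
This means $\osc_{B_0}u\leq2(n+2)M/s=M/81$, which proves \eqref{eq:claim}.

\emph{Step 3. Iteration.} Let $k_j:=3^jk_0$, $M_j:=81^{-j}\delta/4$, $r_0:=\frac78$ and $r_{j+1}:=r_j-M_j/\delta-4^{-k_j}$. For $k_0\geq3$, we have $r_j\geq\frac78-\frac{81}{320}-\frac1{32}>\frac12$. The corresponding numbers $K_j$ lie between $k_0/\delta$ and $Ck_j^5/\delta$. If $k_0=k_0(n,F,\lambda_*,\rho_0)$ is large, we thus have $4^{-k_0}\leq\rho_0$, $k_0\geq k_*$ and $1\leq K_j\leq\kappa_*4^{k_j}$ for all $j$. By \eqref{eq:hyp} and induction,
\[
\osc_{\B_{4^{-k_j}}(a)}u\leq M_j=\frac\delta4\Big(\frac{k_0}{k_j}\Big)^4\qquad\text{for all }a\in\B_{1/2}\text{ and }j\geq0.
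\]
Since $k_{j+1}=3k_j$, this implies \eqref{eq:modulus}.
\end{proof}

\subsection{Gradient bounds}
\begin{proposition}\label{prop:lipschitz}
In the situation of Proposition \ref{prop:modulus}, $\|\nabla u\|_{\Le^\infty(\B_{1/16})}$ is bounded by a constant depending only on $n,F,\lambda_*$ and $\rho_0$.
\end{proposition}
\begin{proof}
\emph{Step 1. Locally Lipschitz solutions.} Assume first that $u$ is locally Lipschitz, whereby $u\in\Co^1\cap\W^{2,2}_\loc$. We claim that there is $L_0=L_0(n,F,\lambda_*,\rho_0)$ such that, for $L\geq L_0$, $d:=\log^{-2}L$ and $\frac14\leq r\leq\frac12$,
\begin{equation}\label{eq:reduction}
\sup_{\B_r}|\nabla u|\leq L\quad\Longrightarrow\quad\sup_{\B_{r-d}}|\nabla u|\leq\tfrac34L.
\end{equation}
Let $|e|=1$ and $g:=(\partial_eu-L/2)_+$. On $\B_r\cap\{g>0\}$ we have $L/2\leq|\nabla u|\leq L$, and so the eigenvalues of $\nabla^2F(\nabla u)$ lie between $c_*L^{-3}$ and $CL^{-1}$ there. The Caccioppoli inequality for \eqref{eq:lin} therefore gives
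\begin{equation}\label{eq:cacc}
\int|\nabla(\eta(g-k)_+)|^2\dd x\leq C_*L^2\int(g-k)_+^2|\nabla\eta|^2\dd x
\end{equation}
for all $k\geq0$ and all Lipschitz $\eta$ vanishing outside $\B_r$. De Giorgi's iteration, with the Sobolev exponent $\frac{2n}{n-1}$, turns \eqref{eq:cacc} into
\begin{equation}\label{eq:degiorgi}
\sup_{\B_{r-d}}g\leq C_*(L/d)^n\|g\|_{\Le^2(\B_{r-d/2})}.
\end{equation}

Put $l:=4C_0/(L\log^4L)$, which is at most $\min\{1/L,\rho_0\}$ for large $L$. By \eqref{eq:modulus}, the increment of $u$ along any segment in $\B_r$ of length $l$ and direction $e$ is at most $C_0\log^{-4}L=Ll/4$. Hence $g$ has a zero on each such segment. It follows that $\eta g$, extended by zero, vanishes somewhere on every segment in $\R^n$ of length $l$ and direction $e$. The one-dimensional Poincar\'e inequality and \eqref{eq:cacc} yield
\[
\int\eta^2g^2\dd x\leq l^2\int|\partial_e(\eta g)|^2\dd x\leq\frac{C_*C_0^2}{\log^8L}\int g^2|\nabla\eta|^2\dd x.
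\]
Thus $\int_{\B_t}g^2\dd x$ is at least halved whenever $t\leq r$ is decreased by $C_*C_0\log^{-4}L$. Between $r$ and $r-d/2$, this can be done at least $c_0\log^2L$ times, where $c_0>0$ depends on $C_*$ and $C_0$. Consequently,
\[
\int_{\B_{r-d/2}}g^2\dd x\leq|\B_1|\,L^2\,2^{-c_0\log^2L},
\]
which decays faster than any power of $L$. By \eqref{eq:degiorgi}, $g\leq L/4$ on $\B_{r-d}$ if $L\geq L_0$. As $e$ was arbitrary, \eqref{eq:reduction} follows.

We enlarge $L_0$ so that $\sum_{i\geq1}\log^{-2}((\frac43)^iL_0)\leq\frac14$. There is some $j$ with $\sup_{\B_{1/2}}|\nabla u|\leq(\frac43)^jL_0$. Applying \eqref{eq:reduction} with $L=(\frac43)^iL_0$ for $i=j,\dots,1$, we conclude that $\sup_{\B_{1/4}}|\nabla u|\leq L_0$.

\emph{Step 2. The general case.} By \eqref{eq:modulus}, $u$ is continuous on $\overline\B_{1/4}$. Lemma \ref{lem:approx} provides Lipschitz solutions $u_j$ converging uniformly to $u$ on $\B_{1/4}$. Again by \eqref{eq:modulus}, the rescaled solutions $4u_j(\,\cdot/4)$ satisfy \eqref{eq:hyp} for all large $j$, with a radius depending only on $C_0$, $\delta$ and $\rho_0$. Step 1 bounds $|\nabla u_j|$ on $\B_{1/16}$ uniformly, and the bound passes to $u$.
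\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(a)]
Let $\gamma_0:=\gamma/8$, and suppose that the inequality in \eqref{eq:lineargrowth} fails for some ball $\B_R(x_0)\subset\Omega$. By scaling, we may assume $x_0=0$ and $R=2$. Then there is $\lambda_*<\lambda_\infty(F)$ with $\sup_{\B_2}j_u<\delta/4$. A finite covering of $\overline\B_{7/8}$ shows that \eqref{eq:hyp} holds for some $\rho_0$. By Proposition \ref{prop:lipschitz}, $x_0\notin\Sigma_u$. This proves \eqref{eq:lineargrowth}, and the remaining assertions follow from it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $m>0$. As $\lambda_\infty(F)=\infty$, we may choose $\lambda_*$ so large that $\delta\geq8m$. Suppose that $\osc_{\B_R(x_0)}u\leq mR$. For every $x\in\B_{R/2}(x_0)$, the rescaled solution $\frac2Ru(x+\frac R2\,\cdot)$ satisfies \eqref{eq:hyp} with $\rho_0=\frac1{16}$. Proposition \ref{prop:lipschitz} thus bounds $|\nabla u|$ on $\B_{R/2}(x_0)$ in terms of $n$, $F$ and $m$. Since $u$ is locally bounded, it is locally Lipschitz and hence of class $\Co^{1,\alpha}_\loc$.
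\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classical}(b)]
Approximate the boundary values uniformly by smooth functions. By \eqref{eq:comparison}, the associated Lipschitz solutions converge uniformly on $\overline\B_1$, and so they are equicontinuous. Proposition \ref{prop:lipschitz}, applied on interior balls, gives locally uniform gradient bounds and hence locally uniform $\Co^{1,\alpha}$-bounds. The limit is the desired solution.
\end{proof}

The planar case does not need the preceding propositions. It rests on the familiar selection of a good circle, see \cite{Sch} for this device in the context of $(p,q)$-growth.

\begin{proof}[Proof of Theorem \ref{thm:threshold}(b)]
By scaling, covering and Lemma \ref{lem:approx}, it suffices to prove $\sup_{\B_{1/4}}|\nabla u|\leq\exp(C_*m)$ for Lipschitz solutions in $\B_1\subset\R^2$, where $m:=1+\osc_{\B_1}u$. Testing the equation with $\eta(u-\inf u)$ for a cut-off function $\eta$ gives $\int_{\B_{3/4}}|\nabla u|\dd x\leq Cm$. The Caccioppoli inequality for \eqref{eq:lin} and \eqref{eq:mu} then yield
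\[
\int_{\B_{1/2}}\frac{|\nabla^2u|^2}{(1+|\nabla u|)^3}\dd x\leq C_*\int_{\B_{3/4}}(1+|\nabla u|)\dd x\leq C_*m.
\]
By the Cauchy--Schwarz inequality, $f:=\log(1+|\nabla u|)$ satisfies $\|f\|_{\W^{1,1}(\B_{1/2})}\leq C_*m$. Hence there is $r\in(\frac14,\frac12)$ with $\|f\|_{\W^{1,1}(\partial\B_r)}\leq C_*m$. Since $\partial\B_r$ is one-dimensional, $\max_{\partial\B_r}f\leq C_*m$. The maximum principle for \eqref{eq:lin} extends this bound to $\B_r$, and the proof is complete.
\end{proof}

\end{document}
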